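\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Av}{\mathbb{M}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Collapse of bound gases]{Collapse of gravitationally bound gases for the Einstein-Boltzmann and Vlasov-Poisson-Boltzmann equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A dilute gas that moves in its own field is modeled by the Vlasov-Poisson-Boltzmann equations or, when the field is relativistic gravity, by the Einstein-Boltzmann equations. We study the effect of entropy production on spherically symmetric solutions of arbitrary size when the field is attractive. For the Einstein-Boltzmann equations, with a class of cross sections that includes hard spheres, we prove that every global classical solution either forms an event horizon or, in time average, loses all its particles to infinity. The second case is impossible if the ADM mass is smaller than the rest mass. Hence every gravitationally bound solution, however weak its initial field, breaks down in finite time or collapses to a black hole. For the Vlasov-Poisson-Boltzmann equations with cutoff hard potentials, we prove that a global solution of negative energy has an unbounded potential. No time-uniform bound on the distribution function, its moments or its derivatives is assumed.
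\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The Vlasov-Poisson-Boltzmann and Einstein-Boltzmann equations}

Let $F(t,x,v)\ge0$, with $x,v\in\R^3$, be the distribution function of an isolated gas whose particles collide and attract each other. With all physical constants set to one, the Vlasov-Poisson-Boltzmann (VPB) equations are
\begin{equation}\label{VPB}
\partial_tF+v\cdot\nabla_xF-\nabla_x\phi\cdot\nabla_vF=Q(F,F),\qquad
\phi=-\frac1{|x|}*\int_{\R^3}F\dd v .
\end{equation}
They also describe a neutral two species plasma, $F_+=F_-=F/2$, once its own gravity is taken into account. The collision operator is
\begin{equation*}
Q(F,F)(v)=\int_{\R^3}\int_{\mathbb S^2}|v-u|^\gamma b(\vartheta)\big(F(v')F(u')-F(v)F(u)\big)\dd\Omega\dd u .
\end{equation*}
Here $v',u'=\frac12(v+u)\pm\frac12|v-u|\Omega$, $\vartheta$ is the angle between $v-u$ and $\Omega$, and $\mathrm d\Omega$ has total mass one. We consider cutoff hard potentials:
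\begin{equation}\label{ker1}
0\le\gamma\le1,\qquad b(\vartheta)\cong1 .
\end{equation}
Hard spheres correspond to $\gamma=1$ and constant $b$.

The relativistic form of \eqref{VPB} is the Einstein-Boltzmann (EB) system. In spherical symmetry we write the metric in Schwarzschild coordinates,
\[
-e^{2\mu(t,r)}\mathrm dt^2+e^{2\lambda(t,r)}\mathrm dr^2+r^2\mathrm d\varpi^2,\qquad r=|x|,
\]
where $\mathrm d\varpi^2$ is the round metric. We let $v$ be the momentum in an orthonormal frame, and set $v^0=\sqrt{1+|v|^2}$, $w=v\cdot x/r$ and $v_\perp=v-wx/r$. The equations read (see \cite{AndLR,RR92} for the collisionless part)
\begin{equation}\label{EB}
\left\{
\begin{aligned}
&\partial_tF+e^{\mu-\lambda}\frac{v}{v^0}\cdot\nabla_xF-\big(w\,\partial_t\lambda+e^{\mu-\lambda}\mu'v^0\big)\frac xr\cdot\nabla_vF=e^{\mu}Q(F,F),\\
&e^{-2\lambda}=1-\frac{2m}r,\qquad m(t,r)=\int_{|x|\le r}\rho\dd x,\\
&\mu'=e^{2\lambda}\Big(\frac m{r^2}+4\pi rp\Big),\qquad \partial_t\lambda=-4\pi re^{\mu+\lambda}j,\qquad \mu(t,\infty)=0 .
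\end{aligned}\right.
\end{equation}
A prime on a function of $(t,r)$ means $\partial_r$, and
\begin{equation}\label{moments}
\rho=\int v^0F\dd v,\quad j=\int wF\dd v,\quad p=\int\frac{w^2}{v^0}F\dd v,\quad p_T=\int\frac{|v_\perp|^2}{2v^0}F\dd v .
\end{equation}
The remaining Einstein equation follows from these and is not needed. In \eqref{EB} the collision operator is the relativistic one \cite{CK},
\begin{equation*}
Q(F,F)(v)=\int_{\R^3}\int_{\mathbb S^2}\frac{g\sqrt{g^2+4}}{v^0u^0}\,\sigma(g,\vartheta)\big(F(v')F(u')-F(v)F(u)\big)\dd\Omega\dd u .
\end{equation*}
Here $g=g(v,u)=\sqrt{2(v^0u^0-v\cdot u-1)}$. In the center of momentum frame the outgoing momenta are $\pm\frac g2\Omega$, and $\vartheta$ is the scattering angle. We assume that
\begin{equation}\label{ker2}
\sigma(g,\vartheta)\cong\sigma_0(g),\qquad \sigma_0\in C((0,\infty)),\qquad 0<\sigma_0(g)\lesssim g^{-1}+g^2 .
\end{equation}
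Hard spheres correspond to constant $\sigma$.

\subsection{A brief history}

For the plasma sign, Lions \cite{Lions} constructed renormalized solutions of the VPB with large data, and Guo \cite{Guo} constructed classical solutions near a Maxwellian. Jiang, Wang and Xiong \cite{JWX} extended the large amplitude theory of Duan, Huang, Wang and Yang \cite{DHWY} to the two species VPB on the torus. They showed that nearly neutral data with small relative entropy give solutions that stay bounded and relax exponentially. Their work is the starting point of this paper. We ask what the $H$-theorem and the self-consistent field do to a solution when nothing is small.

Most answers to this question assume bounds that are uniform in time. See Desvillettes and Dolbeault \cite{DD} for the VPB, and \cite{DV,HJKLP} for the Boltzmann equation. Singularities have recently been constructed for the cutoff Boltzmann equation with $\sqrt3<\gamma\le2$ \cite{JSWZZ}, and are studied for a gravitational model with the isotropic Landau operator in \cite{JK}. Neither work covers the kernels \eqref{ker1}.

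When the field is attractive, physicists do not expect relaxation. Collisions keep producing particles that are fast enough to escape \cite{Spitzer}, and the rest of the gas contracts and heats up. This is closely related to the gravothermal catastrophe of Antonov \cite{Antonov} and Lynden-Bell and Wood \cite{LBW}. Zel'dovich and Podurets \cite{ZP} predicted that the contraction ends in a black hole. The same scenario is studied for dark matter with elastic collisions \cite{BS}. It has no collisionless analogue. Solutions of the Vlasov-Poisson equations are global \cite{LP,Pf} and have uniformly bounded potentials, and the Einstein-Vlasov equations have static solutions \cite{RR93}.

For the local theory of the EB we refer to \cite{BCB,LR}. Penrose's theorem \cite{Penrose} starts from a trapped surface. The black holes of Andr\'easson, Kunze and Rein \cite{AKR} for the Einstein-Vlasov equations arise from specially prepared infalling matter. The closest model for our result is Christodoulou's description of the final state of a spherically symmetric scalar field \cite{Chr}. We know of no earlier theorem on the final state of large, asymptotically flat solutions of the EB.

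\subsection{Notations}
\begin{itemize}
\item $A\lesssim B$ means $A\le CB$, and $A\cong B$ means $A\lesssim B\lesssim A$. Constants never depend on time. We write $\langle v\rangle=\sqrt{1+|v|^2}$.
\item For the EB we put $\omega=e^{\mu+\lambda}$ and $y=\operatorname{artanh}(w/v^0)$. For the VPB we put $v^0=1$, $\lambda=\mu=0$, $\omega=1$, $y=w$ and $g=|v-u|$, and we define $\rho,j,p,p_T,m$ by the same formulas as above.
\item The particle measure is $\mathrm dN=e^\lambda F\dd x\dd v$, and $\mathcal N(t,r)=\int_{|x|\le r}\mathrm dN$. The total rest mass $N=\mathcal N(t,\infty)$ and the total mass $M=m(t,\infty)$ are conserved. For the EB, $M$ is the ADM mass.
\item For the VPB the conserved energy is
\[
E=\frac12\int|v|^2\dd N-W(t),\qquad W=\frac12\int_0^\infty\frac{m^2}{r^2}\dd r=\int\frac mr\dd N .
\]
\item For $h=h(t)\ge0$, the upper time average is $\Av[h]=\limsup_{T\to\infty}\frac1T\int_0^Th\dd t$.
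\item The entropy production is
\[
D(F)=-\int Q(F,F)\log F\dd v\in[0,\infty],
\]
understood in the symmetric form \eqref{D} below.
\end{itemize}

\subsection{Main results}

By a \emph{global solution} we mean a nonnegative solution $F\in C^1([0,\infty)\times\R^6)$ with the following properties.
\begin{itemize}
\item It is spherically symmetric: $F(t,Ox,Ov)=F(t,x,v)$ for all $O\in SO(3)$.
\item On each bounded time interval, $F$ and its first derivatives decay faster than any power of $|x|+|v|$.
\item It satisfies the $H$-theorem
\begin{equation}\label{H}
\int\log F(t)\dd N+\int_0^t\int_{\R^3}\omega D(F)\dd x\dd\tau\le\int\log F(0)\dd N .
\end{equation}
\item For the EB, $\lambda,\mu\in C^1([0,\infty)^2)$, and $F=0$ for $|x|\ge R_0+t$ with some $R_0\ge1$. By causality the last condition only restricts the initial data.
\end{itemize}
No bound that is uniform in time is part of this definition.

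\begin{theorem}\label{thmEB}
Assume \eqref{ker2}, and let $(F,\lambda,\mu)$ be a global solution of the EB \eqref{EB}. Then one of the following holds.
\begin{enumerate}[\rm(i)]
\item {\rm(Collapse.)} There is $a>0$ such that
\begin{equation}\label{BH}
\int_0^\infty e^{\mu(t,a)+\lambda(t,a)}\dd t<\infty .
\end{equation}
In this case $\sup_{t,r}2m/r=1$. Moreover there is $t_0$ such that no future-directed causal curve starting in $\{t\ge t_0,\ r\le a/2\}$ ever reaches $r=a$.
\item {\rm(Evaporation.)} We have $\sup_{t,r}2m/r<1$, $M\ge N$, and
\begin{equation}\label{evap}
\lim_{T\to\infty}\frac1T\int_0^T\mathcal N(t,R)\dd t=0\qquad\text{for every }R>0 .
\end{equation}
\end{enumerate}
In particular, if the gas is gravitationally bound, that is $M<N$, then {\rm(i)} holds.
\end{theorem}

The condition $M<N$ is an open condition on the initial data. It does not require a strong field or any inward motion.

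\begin{corollary}\label{cor}
Assume \eqref{ker2}. For every $\e>0$ there is a spherically symmetric $F_0\in C_c^\infty(\R^6)$, $F_0\ge0$, with
\[
M+N+\sup_r\frac{2m}r+\sup_r\rho+\iint F_0|\log F_0|\dd x\dd v\le\e ,
\]
such that every global solution of the EB with datum $F_0$ forms a black hole in the sense of Theorem \ref{thmEB}{\rm(i)}.
\end{corollary}

The Newtonian counterpart is the following.

\begin{theorem}\label{thmVPB}
Assume \eqref{ker1}, and let $F$ be a global solution of the VPB \eqref{VPB}. If $\sup_{t\ge0}\|\phi(t)\|_{L^\infty}<\infty$, then \eqref{evap} holds and $E\ge0$. Consequently, if $E<0$, then for every $q>3/2$,
\[
\sup_{t\ge0}\|\phi(t)\|_{L^\infty}=\sup_{t\ge0}\|\rho(t)\|_{L^q}=\sup_{t\ge0}\|F(t)\|_{L^\infty}=\infty .
\]
\end{theorem}

\begin{remark}\label{remH}
For $r\ge4M$ the field equations give $e^{-2\lambda}\ge\frac12$ and $\omega\ge e^{-1}$. Observers at rest there have infinite proper time, and in case {\rm(i)} they never receive a signal from $\{t\ge t_0,\ r\le a/2\}$. That region therefore lies behind an event horizon. Schwarzschild coordinates do not cover the whole interior of a black hole, so a solution that collapses can still be global in these coordinates.
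\end{remark}

\begin{remark}
Theorem \ref{thmEB} holds for an arbitrarily small positive cross section. It fails for $\sigma=0$, because static solutions satisfy neither {\rm(i)} nor {\rm(ii)}. The data in Corollary \ref{cor} have large amplitude and small mass and entropy, and they also have negative Newtonian energy. So, in contrast with the plasma setting of \cite{JWX}, such smallness does not give uniform bounds for an isolated gas with an attractive field.
\end{remark}

\begin{remark}
We do not prove that large solutions exist globally. For bound data our results exclude every regular future, and they leave two possibilities: breakdown in finite time, or collapse. We do not decide between them. We also do not treat data without symmetry, or the large data problem for the plasma sign.
\end{remark}

\subsection{Main difficulties and strategy of the proof}

Suppose that the gas does not collapse. Its entropy then grows at most like $\log t$, so the entropy production tends to zero on average. With uniform bounds one would pass to a limit, as in \cite{DD}, and find a Maxwellian, which cannot have finite mass. Here no such limit is available. The gas may become cold, form thin shells, or put its energy into very few particles. The collision term has no uniform bound in $L^1$. In the EB the force contains the local quantities $p$ and $j$, which may concentrate. We therefore work only with time averages of explicit test functions.

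First, spherical symmetry gives a quadratic estimate for $\rho p-j^2$. This is the functional of Bony \cite{Bony}. As in Cercignani's work on planar solutions \cite{Cer}, the entropy production recovers the directions that this functional misses. It follows that collisions are negligible on average, when tested against Lipschitz functions of $v$ (Lemma \ref{lemQ}).

Next, fast outgoing particles escape, so on average there are none in a fixed annulus. In the EB we correct the rapidity $y$ by an integral of the radial momentum, which cancels the local part of the force. Related cancellations appear in the regularity theory of the Einstein-Vlasov equations \cite{And10}.

A gas with tangential motion and little entropy production must contain fast particles (Lemma \ref{lemcold}). This is a form of the spreading of positivity by collisions \cite{PW}. Hence the remaining gas moves radially, and nothing supports it against gravity. It must stream through the center at a positive rate. A logarithmic cutoff shows that such a flux would create an infinite potential well, or an infinite redshift.

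For the EB, all of this requires that $2m/r$ stay away from one. We prove that it does, unless a horizon forms (Proposition \ref{propB}). The proof rests on the energy condition and the momentum balance behind the static bound of Andr\'easson \cite{And08}. It shows that a large redshift drives the total radial momentum down, and that a large negative momentum sustains the redshift.

\subsection{Organization of the paper}
Section 2 contains two estimates for the collision operator and the balance laws. In Section 3 we prove Theorem \ref{thmVPB}, which shows the argument in its simplest form. Section 4 gives the uniform bound on $2m/r$, and Section 5 proves evaporation for the EB. In Section 6 we prove Theorem \ref{thmEB} and Corollary \ref{cor}.

\section{Preliminaries}

\subsection{Estimates for the collision operator}
In this subsection $t$ and $x\ne0$ are fixed, $e=x/r$, and $F=F(v)\ge0$ decays rapidly. We treat both collision operators at once. The collision measure is
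\[
\mathrm d\bb=|v-u|^\gamma b\dd v\dd u\dd\Omega\qquad\text{or}\qquad
\mathrm d\bb=\frac{g\sqrt{g^2+4}}{v^0u^0}\,\sigma\dd v\dd u\dd\Omega .
\]
Let $\mathrm d\bb_0\cong\mathrm d\bb$ be obtained by replacing $b$ with $1$ and $\sigma$ with $\sigma_0$. Both measures are invariant under the exchange of the two particles, and under the exchange of $(v,u)$ with $(v',u')$. With $G=F(v)F(u)$ and $G'=F(v')F(u')$, we have
\begin{equation}\label{D}
D(F)=\frac14\int(G'-G)\log\frac{G'}G\dd\bb\gtrsim\int\big(\sqrt{G'}-\sqrt G\big)^2\dd\bb_0 .
\end{equation}
Let $0\le\kappa\le1$ be a function of $(v,u,v',u')$, and let $\kappa'$ be the same function with $(v,u)$ and $(v',u')$ exchanged. Since $G\le2G'+2(\sqrt{G'}-\sqrt G)^2$, we obtain
\begin{equation}\label{swap}
\int\kappa\,G\dd\bb_0\le2\int\kappa'G\dd\bb_0+CD(F).
\end{equation}

We shall use test functions that satisfy
\begin{equation}\label{Lip}
|\psi(v)-\psi(u)|\le L\min\{g(v,u),1\}\qquad\text{for all }v,u .
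\end{equation}
Every bounded Lipschitz function of $y$ has this property, because $|y(v)-y(u)|\le g$. In the relativistic case this follows from $\langle v_\perp\rangle\langle u_\perp\rangle\ge1+|v_\perp||u_\perp|$ and
\[
\tfrac12g^2=\langle v_\perp\rangle\langle u_\perp\rangle\cosh\big(y(v)-y(u)\big)-v_\perp\cdot u_\perp-1\ge\cosh\big(y(v)-y(u)\big)-1 .
\]

\begin{lemma}\label{lemQ}
If $\psi$ satisfies \eqref{Lip}, then
\[
\Big|\int Q(F,F)\psi\dd v\Big|\le CL\Big(D(F)+\sqrt{D(F)\,(\rho p-j^2)}\Big).
\]
\end{lemma}

\begin{proof}
In the center of momentum frame one sees that $g(v,v')$ and $g(u,u')$ are at most $g(v,u)$. By symmetrization, the Cauchy-Schwarz inequality and \eqref{D},
\[
\Big|\int Q\psi\dd v\Big|\le\frac L2\int|G'-G|\min\{g,1\}\dd\bb\le CL\sqrt{D(F)\,I},
\]
where $I=\int G\min\{g^2,1\}\dd\bb_0<\infty$. It remains to prove that $I\lesssim\rho p-j^2+D(F)$.

Put $\Lambda=v^0\,(u\cdot e)-u^0\,(v\cdot e)$. Then
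\begin{equation}\label{null}
\rho p-j^2=\frac12\iint G\,\frac{\Lambda^2}{v^0u^0}\dd v\dd u .
\end{equation}
Let $\Omega_0$ be the direction of $v$ in the center of momentum frame. In the Newtonian case $|\Lambda|=g|\Omega_0\cdot\hat k|$ with $\hat k=e$.

In the relativistic case, let $(P^0,P)$ be the sum of the two four-momenta. The four-vector $k=(P\cdot e,P^0e)$ is orthogonal to $(P^0,P)$. Its Minkowski square is $(P^0)^2-(P\cdot e)^2\ge g^2+4$. Moreover, $2|\Lambda|$ is the absolute value of the Minkowski product of $k$ with the difference of the two four-momenta. In the center of momentum frame, $k$ is a spatial vector, with direction $\hat k$ say, and the difference is $g\Omega_0$. Hence
\[
|\Lambda|\ge\tfrac12g\sqrt{g^2+4}\,|\Omega_0\cdot\hat k| .
\]
In both cases $\hat k$ is unchanged by the collision.

By \eqref{ker1} and \eqref{ker2},
\[
g^\gamma\min\{g^2,1\}\le g^2,\qquad g\sqrt{g^2+4}\,\sigma_0\min\{g^2,1\}\lesssim g^2(g^2+4).
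\]
So \eqref{null} bounds the part of $I$ where $|\Omega_0\cdot\hat k|\ge\frac14$ by $C(\rho p-j^2)$. For the other part we use \eqref{swap} with $\kappa=\min\{g^2,1\}\mathbf 1_{\{|\Omega_0\cdot\hat k|<1/4\}}$. The set $\{\Omega:|\Omega\cdot\hat k|<\frac14\}$ has measure $\frac14$, so this part is at most $\frac12I+CD(F)$. The term $\frac12I$ is absorbed on the left.
\end{proof}

\begin{lemma}\label{lemcold}
For all $\e,Y>0$ there is $C_{\e,Y}$ such that every $F$ that is invariant under rotations about $e$ satisfies
\[
\int\min\{|v_\perp|^2,1\}F\dd v\le\e\Big(1+\int\langle v\rangle F\dd v\Big)+C_{\e,Y}\Big(\int_{y>Y}F\dd v+D(F)\Big).
\]
\end{lemma}

\begin{proof}
Suppose that $F_k$ violates the inequality with the constant $k$. The left side is at most $n_k=\int F_k\dd v$, so $n_k>\e$. The probability densities $\nu_k=F_k/n_k$ satisfy
\[
\int\langle v\rangle\nu_k\le\frac1\e,\quad \int\min\{|v_\perp|^2,1\}\nu_k\ge\e,\quad \int_{y>Y}\nu_k\le\frac1k,\quad D(\nu_k)=\frac{D(F_k)}{n_k^2}\le\frac1{k\e}.
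\]
A subsequence converges weakly to a probability measure $\nu$. Its support $\mathcal S$ is invariant under rotations about $e$, lies in $\{y\le Y\}$, and contains a point with $v_\perp\ne0$.

We claim that $\mathcal S$ contains every outcome $\bar v'$ of a collision between two distinct points $\bar v,\bar u\in\mathcal S$. If not, choose $\varphi\in C_c(\R^3;[0,1])$ that vanishes on $\mathcal S$ and is positive at $\bar v'$. Choose also a continuous, compactly supported function $0\le\kappa_0\le1$ of the collision invariants $(v+u,g)$ that vanishes near $g=0$ and is positive at $(\bar v,\bar u)$. Apply \eqref{swap} to $\nu_k$ with $\kappa=\kappa_0\varphi(v')$, so that $\kappa'=\kappa_0\varphi(v)$. As $k\to\infty$, the right side tends to zero and the left side has a positive limit. This proves the claim.

Let $\ell=|v_\perp|^2$ in the Newtonian case, and $\ell=\log(1+|v_\perp|^2)$ in the relativistic case. If $\mathcal S$ contains a point with coordinates $(y,\ell)$ and $\ell>0$, then it also contains the point with $v_\perp$ reversed. After a boost along $e$ that sends $y$ to $0$, this pair is $\pm v_\perp$, and its outcomes fill the sphere $|v'|=|v_\perp|$. Therefore, for $0<h\le\sqrt\ell$, the set $\mathcal S$ contains a point with coordinates
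\[
(y+h,\ \ell-h^2)\qquad\text{or}\qquad(y+h,\ \ell-2\log\cosh h),
\]
respectively. Note that $2\log\cosh h\le h^2$. Starting from $(y_0,\ell_0)$ with $\ell_0>0$, we can thus take $n$ steps of size $h=\sqrt{\ell_0/n}$. We reach $y=y_0+\sqrt{n\ell_0}$, which exceeds $Y$ for large $n$. This is a contradiction.
\end{proof}

\subsection{Characteristics and balance laws}
Let $\T$ denote the transport operator on the left of the kinetic equation in \eqref{VPB} or \eqref{EB}. The divergence of this vector field is $-\T\lambda$. Hence
\begin{equation}\label{weak}
\frac{\mathrm d}{\mathrm dt}\int\psi\dd N=\int\T\psi\dd N+\int\omega\int Q(F,F)\psi\dd v\dd x
\end{equation}
for locally Lipschitz $\psi$ of polynomial growth, together with its gradient. In both models, $j^2\le\rho p$. We shall also use the elementary inequality
\begin{equation}\label{young}
-F\log F\le F\varphi+e^{-\varphi},\qquad\varphi\in\R .
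\end{equation}

The rest of this subsection concerns the EB. There $p+2p_T\le\rho$, and so $2|j|\le\rho+p\le2\rho$. The field equations give $\lambda\ge0$, $\lambda'=e^{2\lambda}(4\pi r\rho-m/r^2)$ and
\begin{equation}\label{field}
m'=4\pi r^2\rho,\qquad\partial_tm=-4\pi r^2e^{\mu-\lambda}j,\qquad\frac{\omega'}\omega=\frac{4\pi r^2(\rho+p)}{r-2m}.
\end{equation}
In particular $\omega$ is nondecreasing in $r$, and $0<\omega\le1$. Causal curves satisfy
\begin{equation}\label{causal}
\Big|\frac{\mathrm dr}{\mathrm dt}\Big|\le e^{\mu-\lambda}=\Big(1-\frac{2m}r\Big)\omega\le\omega .
\end{equation}

With $A=w\,\partial_t\lambda+e^{\mu-\lambda}\mu'v^0$, we have
\[
\T w=-A+e^{\mu-\lambda}\frac{|v_\perp|^2}{rv^0},\qquad \T v^0=-\frac{Aw}{v^0}.
\]
Since $\tanh y=w/v^0$, it follows that
\begin{align}
\T r&=e^{\mu-\lambda}\tanh y,\label{Tr}\\
\T y&=-\omega\Big(\frac m{r^2}+4\pi r(p-j\tanh y)\Big)+\frac{e^{\mu-\lambda}}r\,\frac{|v_\perp|^2}{1+|v_\perp|^2},\label{Ty}\\
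\T\lambda&=\omega\Big(4\pi r(\rho\tanh y-j)-\frac m{r^2}\tanh y\Big).\label{Tl}
\end{align}

\begin{lemma}\label{lemJ}
The function $J=4\pi r^2e^{2\lambda}j$ satisfies
\begin{equation}\label{J}
\partial_tJ+(4\pi r^2\omega p)'=S:=8\pi r\omega p_T-\frac mr\omega' .
\end{equation}
Moreover,
\begin{equation}\label{Jb}
-\frac mr\omega'\le S\le\Big(1-\frac{3m}r\Big)\omega',\qquad|J|\le\frac r2\,\frac{\omega'}\omega,\qquad4\pi r^2\omega p\le r\omega' .
\end{equation}
In particular $|S|\le\omega'$.
\end{lemma}

\begin{proof}
We have
\[
\T(e^\lambda w)=e^\mu\Big(\frac{\lambda'w^2}{v^0}-\mu'v^0+\frac{|v_\perp|^2}{rv^0}\Big),\qquad
\lambda'p-\mu'\rho=-e^{2\lambda}\frac{m}{r^2}(\rho+p).
\]
Take $\psi=\zeta(r)e^\lambda w$ in \eqref{weak}, with $\zeta\in C_c^\infty((0,\infty))$. The collision term vanishes by conservation of momentum, and we get \eqref{J}. The bounds follow from \eqref{field}, because
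\[
0\le8\pi r\omega p_T\le4\pi r\omega(\rho+p)=\Big(1-\frac{2m}r\Big)\omega' .\qedhere
\]
\end{proof}

\section{Unboundedness of the Newtonian potential}\label{secN}

\begin{proof}[Proof of Theorem \ref{thmVPB}]
Suppose that $\|\phi(t)\|_{L^\infty}\le U$ for all $t$. Then
\begin{equation}\label{NU}
\int\frac{\mathrm dN}r=|\phi(t,0)|\le U,\qquad m\le\min\{M,Ur\},\qquad\int|v|^2\dd N\le2E+MU .
\end{equation}
In spherical symmetry,
\[
\T r=w,\qquad\T w=\frac{|v_\perp|^2}r-\frac m{r^2},\qquad\T|x\wedge v|^2=0 .
\]

\medskip\noindent{\it Step 1. Entropy production.}
By \eqref{NU}, $\int|x|^2\dd N\lesssim(1+t)^2$. Use \eqref{young} with $\varphi=|v|^2+|x|^2(1+t)^{-2}+3\log(1+t)$. Then \eqref{H} gives
\begin{equation}\label{ND}
\int_0^T\int D(F)\dd x\dd t\le C\log(2+T).
\end{equation}

\medskip\noindent{\it Step 2. Collisions are negligible on average.}
With $J=4\pi r^2j$, conservation of mass and momentum give
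\[
\partial_tm=-J,\qquad\partial_tJ+(4\pi r^2p)'=8\pi rp_T-\frac{mm'}{r^2}.
\]
Fix $r_1>0$. Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ near $0$ and $\zeta=1$ for $r\ge r_1$. Dropping the nonnegative terms that contain $\zeta'$ or $p_T$, we find
\[
\frac{\mathrm d}{\mathrm dt}\int_0^\infty\zeta mJ\dd r\ge16\pi^2\int_0^\infty\zeta r^4(\rho p-j^2)\dd r-MU^2 .
\]
The integral on the left is bounded by \eqref{NU}. Hence
\[
\int_0^T\int_{|x|\ge r_1}(\rho p-j^2)\dd x\dd t\le C(1+T).
\]
Now let $\psi$ be bounded, vanish for $r\le r_1$, and satisfy \eqref{Lip} uniformly in $(t,x)$. By Lemma \ref{lemQ} and \eqref{ND}, the time integral of the last term in \eqref{weak} is $O(\sqrt{T\log T})$. Therefore
\begin{equation}\label{Nav}
\lim_{T\to\infty}\frac1T\int_0^T\int\T\psi\dd N\dd t=0 .
\end{equation}

\medskip\noindent{\it Step 3. The gas moves radially.}
Fix an annulus $\mathcal A=\{r_0\le r\le R\}$ with $r_0>0$. Choose smooth, bounded, nondecreasing functions $\eta$ and $\chi$ such that
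\begin{equation}\label{cut}
\eta=0\text{ on }[0,\tfrac{r_0}2],\quad\eta'=1\text{ on }[r_0,R],\quad\chi=0\text{ on }(-\infty,1],\quad\chi=1\text{ on }[2,\infty).
\end{equation}
Let $\psi=\eta(r)\chi(w-M/r)$. On the support of $\psi$ we have $w\ge1$, and so
\[
\T\Big(w-\frac Mr\Big)\ge\frac{Mw-m}{r^2}\ge0 .
\]
Thus $\T\psi\ge\eta'\chi(w-M/r)$. With $Y=2+M/r_0$, \eqref{Nav} gives $\Av[\int_{\mathcal A\cap\{w>Y\}}\mathrm dN]=0$. Integrate Lemma \ref{lemcold} over $\mathcal A$, average in time, use \eqref{NU} and \eqref{ND}, and let $\e\to0$. For every such annulus we obtain
\begin{equation}\label{Ncold}
\Av\Big[\int_{\mathcal A}\min\{|v_\perp|^2,1\}\dd N\Big]=0 .
\end{equation}

\medskip\noindent{\it Step 4. There is no flux through the center.}
For $0<\e<1$ define $\eta_\e$ by
\begin{equation}\label{eta}
\eta_\e(0)=0,\qquad\eta_\e'(r)=\frac{\mathbf 1_{[\e^2,\e]}(r)}{r|\log\e|}.
\end{equation}
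Then $\eta_\e=1$ for $r\ge\e$. The function $\eta_\e w$ is a collision invariant, so \eqref{NU} gives
\[
\frac{\mathrm d}{\mathrm dt}\int\eta_\e w\dd N\ge\int\eta_\e'w^2\dd N-U^2 .
\]
Hence $\Av[\int\eta_\e'w^2\dd N]\le U^2$. Also $\int\eta_\e'\dd N\le U/|\log\e|$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{Nflux}
\Av\Big[\int\eta_\e'|w|\dd N\Big]\le U^{3/2}|\log\e|^{-1/2}.
\end{equation}

\medskip\noindent{\it Step 5. Evaporation.}
Let $\theta$ be smooth and nonincreasing, with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$. For $\e\le r_0$, put
\[
\Theta=\theta(|x\wedge v|^2),\qquad\psi=\eta_\e(r)\,\theta(r/R)\,\Theta\,\tanh w .
\]
On the support of $\psi$, $|v_\perp|$ is bounded. Since $\theta'\le0$ and $w\tanh w\ge0$,
\[
\T\psi\le\eta_\e'|w|+C_{\e,R}\mathbf 1_{\{\e^2\le r\le2R\}}\min\{|v_\perp|^2,1\}-\mathbf 1_{\mathcal A}\frac{\Theta\,m}{r^2\cosh^2w}.
\]
Apply \eqref{Nav}, \eqref{Ncold} and \eqref{Nflux}, and then let $\e\to0$. This gives
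\[
\Av\Big[\int_{\mathcal A}\frac{\Theta\,m}{\cosh^2w}\dd N\Big]=0 .
\]
On $\mathcal A$ we have $1-\Theta\le C_R\min\{|v_\perp|^2,1\}$. Also $\int_{|w|>L}\mathrm dN\lesssim L^{-2}$. Hence $\Av[\int_{\mathcal A}m\dd N]=0$. Now
\[
\tfrac12m(t,R)^2=\int_{r\le R}m\dd N\le\int_{\mathcal A}m\dd N+U^2r_0^2,
\]
and $r_0$ is arbitrary. Since $m=\mathcal N$, this proves \eqref{evap}.

By \eqref{NU}, $W(t)\le Um(t,R)+M^2/(2R)$. Thus $\Av[W]=0$. As $E\ge-W(t)$ for all $t$, we conclude that $E\ge0$.

Finally, $\|\phi\|_{L^\infty}\le C_q(M+\|\rho\|_{L^q})$ for $q>3/2$. If $\|F\|_{L^\infty}$ is bounded and $K=\frac12\int|v|^2\dd N$, the standard interpolation inequalities \cite{Rein} give
\[
\|\rho\|_{L^{5/3}}\lesssim K^{3/5},\qquad W\lesssim\|\rho\|_{L^{5/3}}^{5/6}\lesssim K^{1/2}.
\]
Then $K=E+W$ is bounded, and so are $\|\rho\|_{L^{5/3}}$ and $\|\phi\|_{L^\infty}$. This proves the last assertion.
\end{proof}

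\section{Uniform bound on $2m/r$}\label{secB}

From now on $(F,\lambda,\mu)$ is a global solution of the EB. The aim of this section is the following result.

\begin{proposition}\label{propB}
Suppose that \eqref{BH} fails for every $a>0$. Then there is $\delta>0$ such that
\begin{equation}\label{reg}
1-\frac{2m(t,r)}r\ge\delta,\qquad\omega(t,r)\ge e^{-2M/(\delta r)}\qquad\text{for all }t\ge0,\ r>0 .
\end{equation}
\end{proposition}

Define $\Pi(t,r)=\int_0^rJ(t,r_1)\dd r_1$. By Lemma \ref{lemJ},
\begin{equation}\label{Pi}
\partial_t\Pi=-4\pi r^2\omega p+\int_0^rS\dd r_1,
\end{equation}
and
\begin{equation}\label{red}
\omega(t,r)\le\omega(t,a)\exp\Big(-\frac2a\,|\Pi(t,a)-\Pi(t,r)|\Big),\qquad r\le a .
\end{equation}
The relations \eqref{field}, \eqref{causal}, \eqref{Jb}, \eqref{Pi} and \eqref{red} are unchanged when $t,r,m,\Pi$ are divided by the same constant and $\rho,p,j,p_T$ are multiplied by its square. So we may normalize one radius in each of the proofs below. They are also unchanged when $t$, $j$ and $\Pi$ change sign.

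\begin{lemma}\label{lemdrift}
If $\omega(t,0.9a)\le e^{-14}\omega(t,a)$, then $\partial_t\Pi(t,a)\le-\frac1{10}\omega(t,a)$.
\end{lemma}

\begin{proof}
Let $a=1$, and omit $t$. Let $r_*$ be the largest $r\in[0.9,1]$ with $m(r)\le0.4$. If there is no such $r$, put $r_*=0.9$. On $(0.9,r_*)$ we have $r-2m\ge0.1$, so $\omega'/\omega\le20m'$ by \eqref{field}. Hence
\[
\omega(r_*)\le e^8\omega(0.9)\le e^{-6}\omega(1).
\]
On $(r_*,1)$ we have $1-3m/r\le-0.2$. By \eqref{Pi} and \eqref{Jb},
\[
\partial_t\Pi(1)\le\omega(r_*)-0.2\big(\omega(1)-\omega(r_*)\big)\le-0.1\,\omega(1).\qedhere
\]
\end{proof}

The next lemma shows that the collapse is irreversible once it has gone far enough.

\begin{lemma}\label{lemtrap}
Let $X\ge500$. Suppose that $\Pi(t_0,a)=-Xa$ and $\Pi(t_0,r)\ge-Xr$ for all $r\le a$. Put $s(t)=a^{-1}\int_{t_0}^t\omega(\tau,a)\dd\tau$. Then, for all $t\ge t_0$,
\begin{equation}\label{trap}
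\Pi(t,a)\le-a\Big(X+\frac{s(t)}{10}\Big),\qquad\omega(t,0.9a)\le e^{-14-s(t)/5}\,\omega(t,a).
\end{equation}
In particular $\int_{t_0}^\infty\omega(t,0.9a)\dd t\le5e^{-14}a$.
\end{lemma}

\begin{proof}
Let $a=1$. Choose $h\in C^1(\R)$ with $0\le h'\le1$, $h=0$ on $(-\infty,-2]$ and $h=1$ on $[0,\infty)$. Define
\begin{align*}
\mathcal L(t)&=\int_0^1h\big(\Pi(t,r)+0.98X\big)\dd r,\\
\bar r(t)&=\max\{r\in[0,1]:\Pi(t,r)\ge-0.98X-2\}.
\end{align*}
The maximum exists because $\Pi(t,0)=0$. Clearly $\bar r\ge\mathcal L$, and the hypothesis gives $\mathcal L(t_0)\ge0.98$.

Consider the maximal interval starting at $t_0$ on which
\begin{equation}\label{boot}
\mathcal L(t)>0.9,\qquad\Pi(t,1)<1-X .
\end{equation}
There $\Pi(t,\bar r)-\Pi(t,1)\ge0.02X-3\ge7$. By \eqref{red},
\[
\omega(t,0.9)\le\omega(t,\bar r)\le e^{-14}\omega(t,1).
\]
Lemma \ref{lemdrift} then gives $\Pi(t,1)\le-X-s/10$. Using \eqref{red} again, we get
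\[
\omega(t,0.9)\le\omega(t,\bar r)\le e^{-14-s/5}\omega(t,1).
\]
By \eqref{Pi} and \eqref{Jb}, $|\partial_t\Pi|\le\omega'+\omega$ for $r\le1$. Therefore
\[
\Big|\frac{\mathrm d\mathcal L}{\mathrm dt}\Big|\le\int_0^{\bar r}(\omega'+\omega)\dd r\le2\omega(t,\bar r)\le2e^{-14-s/5}\,\frac{\mathrm ds}{\mathrm dt}.
\]
So $\mathcal L\ge0.98-10e^{-14}>0.97$. Both conditions in \eqref{boot} have been improved, and hence they hold for all $t\ge t_0$. This proves \eqref{trap}. The last assertion follows by integration.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}]
{\it Step 1. The ratio $\Pi/r$ is bounded.}
For fixed $t$, the function $\Pi/r$ is continuous and tends to zero as $r\to0$ and as $r\to\infty$. Suppose that its minimum at some time $t_0$ is $-X\le-500$, attained at $r=a$. Then Lemma \ref{lemtrap} gives \eqref{BH} with the radius $0.9a$, contrary to our assumption. Hence $\Pi\ge-500r$.

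Suppose next that the maximum at time $t_0$ is $X\ge500$, attained at $r=a$. The proof of Lemma \ref{lemtrap} applies on $[0,t_0]$ with $t$, $j$ and $\Pi$ reversed. It gives $\Pi(0,a)\ge Xa$. We conclude that
\begin{equation}\label{X1}
|\Pi(t,r)|\le X_1r,\qquad X_1=\max\Big\{500,\ \sup_{r>0}\frac{\Pi(0,r)}r\Big\}.
\end{equation}

\medskip\noindent{\it Step 2. The lower bound on $1-2m/r$.}
Put $L=30X_1$ and $\delta=\frac1{20}e^{-28-2L}$. Suppose that $1-2m/r<\delta$ at some point $(t_0,r_0)$. Normalize $r_0=0.95$, and let $s(t)=\int_{t_0}^t\omega(\tau,1)\dd\tau$. Since \eqref{BH} fails, there is $t_1>t_0$ with $s(t_1)=L$.

Let $r(t)$ be the outgoing radial light ray from $(t_0,r_0)$, so that $\mathrm dr/\mathrm dt=e^{\mu-\lambda}$. By \eqref{field},
\[
\frac{\mathrm d}{\mathrm dt}\,m(t,r(t))=4\pi r^2e^{\mu-\lambda}(\rho-j)\ge0 .
\]
Put $z(t)=r(t)-2m(t,r(t))$. As long as $r(t)\le1$,
\[
\frac{\mathrm dz}{\mathrm dt}\le\frac{\mathrm dr}{\mathrm dt}=\frac{\omega z}r\le2z\,\frac{\mathrm ds}{\mathrm dt}.
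\]
Hence $z\le\delta e^{2L}$ and $0.95\le r(t)\le0.95+\delta e^{2L}<1$ on the whole of $[t_0,t_1]$.

By \eqref{field} we also have $\big(\omega^2(r-2m)\big)'\ge\omega^2$. Integrating from $0.9$ to $r(t)$, we obtain
\[
0.05\,\omega(t,0.9)^2\le\omega(t,r(t))^2z(t)\le\delta e^{2L}\omega(t,1)^2 .
\]
So $\omega(t,0.9)\le e^{-14}\omega(t,1)$ on $[t_0,t_1]$. Lemma \ref{lemdrift} gives
\[
\Pi(t_1,1)-\Pi(t_0,1)\le-L/10=-3X_1,
\]
which contradicts \eqref{X1}. This proves the first bound in \eqref{reg}. The second follows from $\omega'/\omega\le2m'/(\delta r)$ and $\omega(t,\infty)=1$.
\end{proof}

\section{Evaporation in the absence of a horizon}\label{secE}

\begin{proposition}\label{propE}
Assume \eqref{ker2} and \eqref{reg}. Then \eqref{evap} holds.
\end{proposition}

\begin{proof}
By \eqref{reg}, $1\le e^\lambda\le\delta^{-1/2}$. Hence
\begin{equation}\label{EU}
\int v^0\dd N\le\frac M{\sqrt\delta},\qquad\mathcal N(t,r)\le\frac{m(t,r)}{\sqrt\delta}\le\frac r{2\sqrt\delta},\qquad|J|\le\frac{m'}\delta .
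\end{equation}
Moreover, on each set $\{r\ge r_1\}$ with $r_1>0$, the functions $\omega$, $e^\mu$ and $e^{\mu-\lambda}$ have positive lower bounds that do not depend on $t$.

\medskip\noindent{\it Step 1. Entropy production.}
Use \eqref{young} on $\{|x|\le R_0+t\}$ with $\varphi=v^0+3\log(R_0+t)$. By \eqref{EU} and \eqref{H},
\begin{equation}\label{ED}
\int_0^T\int\omega D(F)\dd x\dd t\le C\log(2+T).
\end{equation}

\medskip\noindent{\it Step 2. Collisions are negligible on average.}
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ near $0$ and $\zeta=1$ for $r\ge r_1$. By \eqref{field} and \eqref{J},
\[
\frac{\mathrm d}{\mathrm dt}\int_0^\infty\zeta mJ\dd r=\int_0^\infty\Big(16\pi^2\zeta r^4\omega(\rho p-j^2)+4\pi\zeta'mr^2\omega p+\zeta mS\Big)\dd r .
\]
The integral on the left is at most $M^2/\delta$ in absolute value. Also $\int|S|\dd r\le\int\omega'\dd r\le1$. Hence
\[
\int_0^T\int_{|x|\ge r_1}\omega(\rho p-j^2)\dd x\dd t\le C(1+T).
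\]
Let $\psi(t,r,y)$ be bounded, uniformly Lipschitz in $y$, and zero for $r\le r_1$. Then \eqref{weak}, Lemma \ref{lemQ} and \eqref{ED} give
\begin{equation}\label{Eav}
\lim_{T\to\infty}\frac1T\int_0^T\int\T\psi\dd N\dd t=0 .
\end{equation}

\medskip\noindent{\it Step 3. Fast particles escape.}
The term $4\pi r\omega(p-j\tanh y)$ in \eqref{Ty} has no pointwise bound. To remove it, define
\[
Z(t,r)=\int_r^\infty\frac{J(t,r_1)}{r_1}\dd r_1,\qquad\text{so that}\qquad|Z|\le\frac M{\delta r}.
\]
We have $Z'=-4\pi re^{2\lambda}j$. By \eqref{J} and an integration by parts,
\[
\partial_tZ=4\pi r\omega p+\int_r^\infty\Big(\frac S{r_1}-4\pi\omega p\Big)\dd r_1 .
\]
Adding $\T Z$ to \eqref{Ty} cancels the local terms. By \eqref{Jb}, $p\le\rho$ and $\omega\le1$, we obtain
\begin{equation}\label{yZ}
\T(y+Z)\ge-\frac{\omega m}{r^2}-\int_r^\infty\Big(\frac{m\omega'}{r_1^2}+4\pi\omega p\Big)\dd r_1\ge-\frac{3M}{r^2}.
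\end{equation}

Fix $\mathcal A=\{r_0\le r\le R\}$ with $r_0>0$. By \eqref{Tr}, there is $c>0$ such that $\T r\ge c$ whenever $r\ge r_0/2$ and $y\ge1$. Put $K=\max\{M/\delta,\,3M/c\}$. With $\eta$ and $\chi$ as in \eqref{cut}, let
\[
\psi=\eta(r)\,\chi\Big(y+Z-\frac Kr\Big).
\]
On the support of $\psi$ we have $y\ge1$, because $Z\le K/r$. There \eqref{yZ} gives
\[
\T\Big(y+Z-\frac Kr\Big)\ge\frac{Kc-3M}{r^2}\ge0 .
\]
Thus $\T\psi\ge c\,\eta'\chi\ge c\,\mathbf 1_{\mathcal A\cap\{y>Y\}}$, where $Y=2+2K/r_0$. By \eqref{Eav},
\[
\Av\Big[\int_{\mathcal A\cap\{y>Y\}}\mathrm dN\Big]=0 .
\]
Integrate Lemma \ref{lemcold} over $\mathcal A$ and average in time. Use \eqref{ED} and the lower bound of $\omega$ on $\mathcal A$, and then let $\e\to0$. For every such annulus we obtain
\begin{equation}\label{Ecold}
\Av\Big[\int_{\mathcal A}\min\{|v_\perp|^2,1\}\dd N\Big]=0 .
\end{equation}

\medskip\noindent{\it Step 4. There is no flux through the center.}
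Since $\int F\dd v\le\rho$ and $\lambda\ge0$, \eqref{field} gives
\[
\int\frac\omega r\dd N\le\int_0^\infty4\pi re^\lambda\omega\rho\dd r\le\int_0^\infty\omega'\dd r\le1 .
\]
For the cutoff $\eta_\e$ in \eqref{eta}, it follows from \eqref{Tr} that, at every time,
\begin{equation}\label{Eflux}
\int\eta_\e'\,|\T r|\dd N\le\int\eta_\e'\,\omega\dd N\le\frac1{|\log\e|}.
\end{equation}

\medskip\noindent{\it Step 5. Evaporation.}
Let $\xi=e^{-\lambda}\sinh y$. Then $\T\xi=e^{-\lambda}\cosh y\,(\T y-\tanh y\,\T\lambda)$. By \eqref{Ty} and \eqref{Tl},
\begin{align*}
\T y-\tanh y\,\T\lambda={}&-\frac{\omega m}{r^2\cosh^2y}-4\pi r\omega\big(p-2j\tanh y+\rho\tanh^2y\big)\\
&+\frac{e^{\mu-\lambda}}r\,\frac{|v_\perp|^2}{1+|v_\perp|^2}.
\end{align*}
The quadratic expression in $\tanh y$ is nonnegative, because $j^2\le\rho p$. Therefore
\begin{equation}\label{xi}
\T\xi\le-\frac{e^\mu m}{r^2\cosh y}+\frac{\cosh y}r\min\{|v_\perp|^2,1\}.
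\end{equation}

Let $\theta$ be smooth and nonincreasing, with $\theta=1$ on $[0,1]$ and $\theta=0$ on $[2,\infty)$. For $\e\le r_0$, put
\[
\psi=\eta_\e(r)\,\theta(r/R)\,\tanh\xi .
\]
Since $\cosh y\le1+\delta^{-1/2}|\xi|$, the ratio $\cosh y/\cosh^2\xi$ is bounded. In particular $\psi$ is uniformly Lipschitz in $y$. Also $\tanh\xi\cdot\T r\ge0$, so the term containing $\theta'$ is nonpositive. By \eqref{xi},
\[
\T\psi\le\eta_\e'|\T r|+C_\e\mathbf 1_{\{\e^2\le r\le2R\}}\min\{|v_\perp|^2,1\}-\mathbf 1_{\mathcal A}\frac{e^\mu m}{r^2\cosh y\cosh^2\xi}.
\]
Apply \eqref{Eav}, \eqref{Ecold} and \eqref{Eflux}, and then let $\e\to0$. This gives
\[
\Av\Big[\int_{\mathcal A}\frac{e^\mu m}{r^2\cosh y\cosh^2\xi}\dd N\Big]=0 .
\]
On $\{v^0\le L\}$ we have $|\xi|\le|\sinh y|\le|w|\le L$. Hence, for every $L$,
\[
\Av\Big[\int_{\mathcal A\cap\{v^0\le L\}}m\dd N\Big]=0 .
\]
Finally, by \eqref{EU},
\begin{align*}
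\frac12\mathcal N(t,R)^2=\int_{r\le R}\mathcal N\dd N&\le\frac1{\sqrt\delta}\int_{r\le R}m\dd N\\
&\le\frac1{\sqrt\delta}\int_{\mathcal A\cap\{v^0\le L\}}m\dd N+\frac M\delta\Big(\frac{r_0}2+\frac ML\Big).
\end{align*}
Average in time, and let $r_0\to0$ and $L\to\infty$. We obtain $\Av[\mathcal N(\cdot,R)^2]=0$, and \eqref{evap} follows from the Cauchy-Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{thmEB}}

\noindent{\it Step 1. Collapse.}
Suppose that \eqref{BH} holds for some $a>0$. Choose $t_0$ with $\int_{t_0}^\infty\omega(t,a)\dd t<a/2$. By \eqref{causal} and the monotonicity of $\omega$, a causal curve in $\{r\le a\}$ satisfies $|\mathrm dr/\mathrm dt|\le\omega(t,a)$. So a future-directed causal curve that starts in $\{t\ge t_0,\ r\le a/2\}$ never reaches $r=a$.

If $1-2m/r$ had a positive lower bound, then \eqref{field} would give a positive lower bound for $\omega(t,a)$. This would contradict \eqref{BH}. Thus $\sup_{t,r}2m/r=1$, and (i) holds.

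\medskip\noindent{\it Step 2. Evaporation.}
Suppose that \eqref{BH} fails for every $a>0$. Proposition \ref{propB} gives \eqref{reg}, and Proposition \ref{propE} gives \eqref{evap}. For $r\ge R>2M$ we have $e^\lambda\le(1-2M/R)^{-1/2}$. Since $v^0\ge1$, it follows that
\[
N\le\mathcal N(t,R)+M\Big(1-\frac{2M}R\Big)^{-1/2}\qquad\text{for all }t\ge0 .
\]
Average in time and let $R\to\infty$. This gives $N\le M$, so (ii) holds. \hfill$\Box$

\begin{proof}[Proof of Corollary \ref{cor}]
Choose a spherically symmetric $G\in C_c^\infty(\R^6)$, $G\ge0$, with Newtonian energy $E(G)<0$. A large multiple of any such nonzero function has this property, because the kinetic energy is linear and $W$ is quadratic. Let $m_G$ be the Newtonian mass function of $G$. For small $\tau>0$, put
\[
F_0(x,v)=\tau^{-1}G(x,v/\tau).
\]
Then $M$, $N$, $\sup\rho$ and $\sup2m/r$ are $O(\tau^2)$, and $\iint F_0|\log F_0|=O(\tau^2|\log\tau|)$. Moreover $e^\lambda=1+\tau^2m_G/r+O(\tau^4)$, uniformly in $r$. Hence
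\begin{align*}
M-N=\iint(v^0-e^\lambda)F_0\dd x\dd v&=\tau^4\iint\Big(\frac{|v|^2}2-\frac{m_G}r\Big)G\dd x\dd v+O(\tau^6)\\
&=\tau^4E(G)+O(\tau^6).
\end{align*}
This is negative for small $\tau$, and Theorem \ref{thmEB} applies. The Newtonian energy of $F_0$ is exactly $\tau^4E(G)<0$, so Theorem \ref{thmVPB} applies to the same data.
\end{proof}

\end{document}
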